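\documentclass[11pt,oneside]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\en}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\nm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\cum}{cum}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\avg}{avg}

\title{Specific heat of the planar Ising model with weak random bonds}
\author{Claude}
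\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the double-logarithmic law predicted by Dotsenko and Dotsenko for the square-lattice Ising model with weak quenched bond disorder. For independent couplings with an arbitrary bounded law and a small fixed amplitude, the quenched free energy has a singularity $t^2\log\log(1/|t|)$, with the same coefficient on both sides of the singular point. We also prove the crossover formula that connects this law to Onsager's logarithm, uniformly in the strength of the disorder. The proof follows two temperature derivatives through an exact renormalization map. It uses neither replicas nor self-duality, and it accounts for rare regions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

The specific heat of the planar Ising model diverges logarithmically at the critical point \cite{On}. Since real magnets contain impurities, it is a basic question what becomes of this singularity when the couplings are random. Harris \cite{Ha} argued that weak disorder is harmless when the specific heat exponent of the pure model is negative, and changes the critical behavior when it is positive. The planar Ising model lies exactly on the border.

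In the early 1980s, Dotsenko and Dotsenko \cite{DD} used replicas to relate the random-bond model to a Gross--Neveu model with zero components. For disorder of amplitude $\lambda$, they predicted that the specific heat behaves as
\begin{equation}\label{eq:DD}
\lambda^{-2}\log\Bigl(1+c\lambda^2\log\frac1{|\beta-\beta_c|}\Bigr).
\end{equation}
Thus any amount of disorder should turn the logarithm into a double logarithm. The theory was developed further by Shalaev, Shankar and Ludwig \cite{Sha,Shn,Lu}, and simulations support it \cite{HPPV}. Its derivation is perturbative and does not see rare regions. These produce Griffiths singularities \cite{Gr}, and for layered disorder the specific heat is finite \cite{MW}. The prediction has therefore been disputed; see \cite{Mc}.

On the mathematical side, the pure critical model is well understood. In particular, Chelkak, Hongler and Izyurov \cite{CHI} proved convergence and fusion rules for all correlations of its primary fields. The pure behavior of the energy correlations is known to survive weak finite-range \cite{GGM} and quasi-periodic \cite{GM} perturbations, which are irrelevant in the sense of the renormalization group. For random bonds, the classical results are the absence of latent heat \cite{AW}, a lower bound on the correlation length exponent \cite{CCFS}, and critical behavior at self-dual points \cite{CSh}. Recent preprints of OpenAI treat weak disorder \emph{at} the critical temperature. They obtain quenched convergence of interfaces to SLE$_3$ \cite{O4} and, for two-valued couplings and assuming estimates from \cite{O1}, the growth $(\log r)^{1/4+o(1)}$ of the relative second moment of the spin correlation \cite{O3}. To our knowledge, the singularity of the free energy has remained open. In this paper we determine it.

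\subsection{Main results: the singularity of the free energy}

Let $\omega_e$, indexed by the edges of $\Z^2$, be i.i.d.\ bounded random variables with mean zero and variance one. We write $\P$ and $\E$ for their law and expectation. Put $J_e=1+\lambda\omega_e$ and $\Lambda_r=[-r,r]^2\cap\Z^2$. The quenched free energy is
\[
f(\beta)=\lim_{r\to\infty}\frac1{|\Lambda_r|}\,\E\log\sum_{\sigma\in\{\pm1\}^{\Lambda_r}}\exp\Bigl(\beta\sum_{e=(vv')\subset\Lambda_r}J_e\sigma_v\sigma_{v'}\Bigr).
\]
It is convex, so it has one-sided derivatives $f'_\pm$, and $f''$ is a positive measure. The specific heat is $\beta^2f''$. Let $\beta_0=\frac12\log(1+\sqrt2)$ be the critical point of the pure model.

\begin{thm}\label{thm:main}
There is $\lambda_0>0$, depending on the law of $\omega_e$, with the following property. For every $\lambda\in(0,\lambda_0)$ there exist
\[
\beta_c=\beta_0+O(\lambda^2),\qquad A=\frac{1+O(\lambda)}{\lambda^2\beta_0^2},\qquad B\in\mathbb R,
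\]
such that $f$ is differentiable at $\beta_c$ and, as $t\to0$ from either side,
\begin{equation}\label{eq:main}
f(\beta_c+t)=f(\beta_c)+f'(\beta_c)\,t+\frac{t^2}2\Bigl(A\log\log\frac1{|t|}+B+o(1)\Bigr).
\end{equation}
Moreover, as $t\downarrow0$, the total variation on $[\beta_c-t,\beta_c+t]$ of the measure
\begin{equation}\label{eq:TV}
f''(d\beta)-\Bigl(A\log\log\frac1{|\beta-\beta_c|}+B\Bigr)d\beta
\end{equation}
is $o(t)$.
\end{thm}

The second theorem is uniform in the strength of the disorder. It gives \eqref{eq:DD} with $c=\frac8\pi\beta_0^2$, which is Onsager's amplitude.

\begin{thm}\label{thm:cross}
Uniformly in $\lambda\in(0,\lambda_0)$ and $0<|t|\le\lambda/10$,
\[
\frac{f'_\pm(\beta_c+t)-f'(\beta_c)}{t}=A\log\Bigl(1+\frac8\pi\beta_0^2\lambda^2\log\frac1{|t|}\Bigr)+O(\lambda^{-1}).
\]
\end{thm}

No symmetry of the law of $\omega_e$ is assumed. The proof also applies to random multi-spin interactions; see Remark \ref{rem:general}. Two things are not claimed. First, \eqref{eq:TV} describes the specific heat in the mean, hence outside a set of density zero at $\beta_c$; we do not prove that $f$ is twice differentiable at every $\beta\ne\beta_c$. Second, $\beta_c$ is constructed as a singular point of the free energy, and we do not prove that it is also the threshold for spontaneous magnetization.

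\subsection{Relation to earlier methods}

We use a polymer renormalization group in the spirit of \cite{BY}, with rare regions treated separately as in \cite{BK}. The closest work is \cite{O1,O3}. Renormalization by conditional expectations in the critical Ising measure, together with a form of Proposition \ref{prop:fusion}, appears in \cite{O1}. The preprint \cite{O3} develops this for random interactions. There one finds the integration of isolated large terms as positive weights, the decay of the effective variance like $1/k$ at scale number $k$, and the computation of flow coefficients from finitely many energy insertions. Sections \ref{sec:map}--\ref{sec:flow} share these ideas. We do not use any result of these preprints as an input.

What is added here is, first, the control of the flow on intervals of temperatures, with two derivatives. Second, we show that the squared response to the temperature is asymptotically proportional to the effective variance. All errors must be summable for this purpose, since an estimate $k^{-1+o(1)}$ would not produce a double logarithm. Third, we give a short fermionic proof of Proposition \ref{prop:fusion}, valid at all lattice scales and without loss in the exponents.

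\subsection{Outline of the proofs and organization of the paper}

Section \ref{sec:pure} concerns the pure model. We show that any even local function looks, from a distance and under any boundary condition, like a constant plus a multiple of the energy density.

In Section \ref{sec:map} we construct a map that replaces an interaction at scale $L^k$ by one at scale $L^{k+1}$ and preserves the partition function. Section \ref{sec:random} gives moment estimates for this map.

In Section \ref{sec:flow} we derive recursions for the variance $g_k$ of the effective local temperature and for its normalized response $z_k$ to a change of $\beta$. Up to bounded oscillations of the coefficients, they read
\[
g_{k+1}\approx g_k-2bg_k^2,\qquad z_{k+1}\approx z_k-bg_kz_k,\qquad b=\tfrac8\pi\log L .
\]
Thus $z_k^2$ is of order $1/k$. In Section \ref{sec:proofs} we construct $\beta_c$ and show that scale $k$ contributes a multiple of $z_k^2$ to the specific heat. The sum over $k\lesssim\log(1/|t|)$ is the double logarithm. The Appendix contains the proof of a bound on fermionic correlations.

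\section{Local functions in the pure critical model}\label{sec:pure}

\subsection{Notation and mixing}

Let $\av\cdot$ be the expectation in the unique Gibbs measure of the pure model at $\beta_0$. A \emph{local function} $F$ depends on finitely many spins, and $\nm F$ is its supremum norm. It is \emph{even} if $F(-\sigma)=F(\sigma)$ and \emph{centered} if $\av F=0$. For a finite set $S$, we write $P_SF$ for the conditional expectation given the spins outside $S$. As in \cite{CHI}, the energy density of an edge $e=(vv')$ is the centered function
\[
\en_e=\sqrt2\,\sigma_v\sigma_{v'}-1 .
\]
Edges are identified with their midpoints. The symbol $|\cdot|$ applied to a point is the Euclidean norm, while ``distance'' and ``diameter'' refer to the $\ell^\infty$ norm. Until Section \ref{sec:flow}, $C$ and $c$ denote positive absolute constants.

The following lemma also appears in \cite{O2}.

\begin{lem}\label{lem:mix}
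Consider the Ising model on a finite subgraph of $\Z^2$, with couplings in $[0,\beta_0]$, arbitrary external fields, and possibly some frozen spins. Let $X\subset\Lambda_r$ and $X'\cap\Lambda_{2r}=\emptyset$, where $r\ge1$. Let $\cZ(\xi,\xi')$ be the partition function with spins $\xi$ on $X$ and $\xi'$ on $X'$. Then
\[
\cZ(\xi,\xi')\,\cZ(\zeta,\zeta')\le C\,\cZ(\xi,\zeta')\,\cZ(\zeta,\xi')\qquad\text{for all }\xi,\xi',\zeta,\zeta'.
\]
\end{lem}

\begin{proof}
Summing out spins preserves log-supermodularity \cite{KR}. Hence
\[
D(\xi,\xi')=\log\frac{\cZ(\xi,\xi')\cZ(-,-)}{\cZ(\xi,-)\cZ(-,\xi')}
\]
is increasing in both arguments and lies in $[0,D(+,+)]$. It suffices to bound $D(+,+)$.

Replace frozen spins by the fields they induce, and contract $X,X'$ to vertices $v,v'$. Adjust the fields at $v,v'$ so that the law of $(\sigma_v,\sigma_{v'})$ is proportional to $\exp(\frac14D(+,+)\sigma_v\sigma_{v'})$. By \cite[Corollary 1.3]{DSS}, the covariance of two spins of a ferromagnet in arbitrary fields is at most their correlation in zero field. The latter is the probability that $X$ and $X'$ are connected in the FK representation. By monotonicity and the RSW estimates of \cite{DHN}, it is at most $1-c$. Thus $\tanh\frac14D(+,+)\le1-c$.
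\end{proof}

Consequently, if $F$ depends on the spins in $\Lambda_r$ and $F'$ on the spins outside $\Lambda_{2r}$, then
\begin{equation}\label{eq:smooth}
\nm{P_{\Lambda_{2r}}F}\le C\av{|F|},\qquad \nm{\av{F'\mid\sigma_{\Lambda_r}}}\le C\av{|F'|}.
\end{equation}

\subsection{Fermions}

A \emph{corner} $z$ is the midpoint of a segment joining a vertex $z^\circ$ to an adjacent dual vertex $z^\bullet$. Corners fall into four translation classes, called types. The fermion is the spin--disorder pair $\chi_z=\sigma_{z^\circ}\mu_{z^\bullet}$. We use the sign conventions of \cite[Section 2]{CHI}, with one value of the Dirac spinor $\eta_z$ fixed for each type. Put $G(z,w)=\av{\chi_z\chi_w}$ and $G(z,z)=0$. A real function $h$ on corners is called a \emph{solution} if $\eta h$ is s-holomorphic. We recall the following standard facts; see \cite[Sections 2.3--2.5 and 4.1--4.3]{CHI} and \cite{CS,HS}.

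\begin{enumerate}[label=(F\arabic*)]
\item Correlations of fermions at distinct corners are Pfaffians of $G$. If $z,w$ are opposite corners adjacent to an edge $e$, then $\en_e=\pm\chi_z\chi_w$.

\item One has $G(z,w)=\mathrm{const}\cdot\operatorname{Re}\bigl(\bar\eta_z\bar\eta_w/(z-w)\bigr)+O(|z-w|^{-2})$, and
\begin{equation}\label{eq:ee}
\av{\en_e\en_{e'}}=2\pi^{-2}|e-e'|^{-2}+O(|e-e'|^{-3}).
\end{equation}

\item The function $G(\cdot,w)$ is a solution away from $w$. Solutions are discrete harmonic on each type. Let $\Gamma_r$ be a closed chain of corners along the boundary of $\Lambda_r$. Every solution in $\Lambda_{r+2}$ satisfies the Cauchy formula $h(z)=\sum_{w\in\Gamma_r}\alpha_r(w)G(z,w)h(w)$ in $\Lambda_{r-2}$, with bounded weights $\alpha_r$ independent of $h$ and $z$.

\item For $m=0,1$, the functions $z\mapsto\operatorname{Re}(\bar\eta_z\alpha z^m)$, $\alpha\in\mathbb C$, form a two-dimensional space $\cH_m$ of solutions. The quarter turn acts on $\cH_m$ with eigenvalues $e^{\pm i\pi(2m+1)/4}$. A solution in $\Lambda_R$ bounded by one decomposes as $h_0+h_1+h_2$, with $h_0\in\cH_0$, $h_1\in\cH_1$ and $|h_m|\le C(r/R)^m$ on $\Lambda_r$, $1\le r\le R/2$. Here $h_0,h_1$ are fixed linear functions of the values near the origin. This is the discrete Taylor formula.
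\end{enumerate}

For horizontal edges we use in (F1) the two corners whose segments are parallel to $(1,1)$, and for vertical edges those parallel to $(1,-1)$. Different edges then use different corners, and the rule is invariant under the quarter turn.

\begin{lem}\label{lem:fermion}
Let $z,w$ be corners at distance at least $\rho\ge100$ from each other and from the spins on which a local function $F$ depends. Then $|\av{\chi_z\chi_wF}|\le C\rho^{-1}\nm F$, for any choice of the disorder line.
\end{lem}

The proof is postponed to the Appendix.

\subsection{The fusion estimate}

\begin{prop}\label{prop:fusion}
For every even local function $F$, the limit
\[
a(F)=\lim_{|e|\to\infty}\tfrac12\pi^2|e|^2\av{F\en_e}
\]
exists. If $F$ depends on the spins in $\Lambda_r$, $r\ge1$, then $|a(F)|\le Cr\nm F$, and for $S\supset\Lambda_R$ with $R\ge2r$,
\begin{equation}\label{eq:fusion}
\nm{P_SF-\av F}\le C(r/R)^\Delta\av{|F|}.
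\end{equation}
Here $\Delta=1$ in general, $\Delta=2$ if $a(F)=0$, and $\Delta=3$ if $a(F)=0$ and $F$ is invariant under the quarter turn.
\end{prop}

We call $a(F)$ the \emph{charge} of $F$. By its definition, it is invariant under translations and quarter turns, and
\[
a(1)=0,\qquad a(\en_e)=1,\qquad a(P_SF)=a(F).
\]

\begin{proof}
We may assume that $S=\Lambda_R$ and, by \eqref{eq:smooth}, that $r$ and $R/r$ exceed a large constant. Let $F_\xi$ be the indicator of $\{\sigma=\pm\xi\text{ on }\Lambda_r\}$ divided by its probability $\pi_\xi$. Thus $F=\sum_\xi\pi_\xi F(\xi)F_\xi$, where $\xi$ is taken modulo the global flip. Define $F'_{\xi'}$ in the same way for the ring $\Lambda_{R+1}\setminus\Lambda_R$. Then $P_SF(\xi')=\av{FF'_{\xi'}}$.

\emph{A determinant formula.} The function $F_\xi$ is proportional to a product of factors $1+\alpha_e\en_e$ over the edges of $\Lambda_r$. By (F1), this product has the form $\exp(\frac12\chi\cdot M\chi)$ with $M$ antisymmetric. The rules of Gaussian Berezin integration show that its expectation has square $\det(1-MG)$. They also show that, after tilting by $F_\xi$, the correlations of the other fermions are Pfaffians of $G+GTG$, where $T=T^\xi=(1-MG)^{-1}M$ is antisymmetric. In the same way, tilting by $F'_{\xi'}$ replaces $G$ by $G+Q$, where $Q$ is antisymmetric and is a solution in each variable in $\Lambda_{R/2}$. Therefore
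\[
\av{F_\xi F'_{\xi'}}^2=\frac{\det(1-M(G+Q))}{\det(1-MG)}=\det(1-TQ).
\]

\emph{Bounds on $Q$ and $T$.} Let $z\in\Gamma_{R/4}$ and $w\in\Gamma_{R/6}$. In $\av{\chi_z\chi_wF'_{\xi'}}$ we may replace $F'_{\xi'}$ by its conditional expectation given $\sigma_{\Lambda_{R/2}}$. This function depends only on the boundary of $\Lambda_{R/2}$ and is bounded by \eqref{eq:smooth}. Lemma \ref{lem:fermion} gives $|Q(z,w)|\le C/R$, and the Cauchy formula extends this bound to all $z,w$ in $\Lambda_{R/8}$.

Similarly, replacing $F_\xi$ by $P_{\Lambda_{2r}}F_\xi$, we get $|GTG|\le C/r$ on $\Gamma_{3r}\times\Gamma_{4r}$. By the Cauchy formula, the bilinear form defined by $T$ on solutions in $\Lambda_{5r}$ is thus given by a kernel on $\Gamma_{3r}\times\Gamma_{4r}$ of $\ell^1$ norm at most $Cr$. Hence, for kernels $Q_i$ that are solutions in each variable in $\Lambda_{5r}$,
\begin{equation}\label{eq:trace}
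|\tr(TQ_1\cdots TQ_n)|\le\prod_{i=1}^n\bigl(Cr\sup|Q_i|\bigr),
\end{equation}
with suprema taken over $\Lambda_{5r}\times\Lambda_{5r}$.

\emph{Expansion.} Let $E$ span the antisymmetric part of $\cH_0\otimes\cH_0$. By (F4), on $\Lambda_{5r}\times\Lambda_{5r}$ we have $Q=\alpha E+Q'+O(r^2/R^3)$. Here $|\alpha|\le C/R$, and $Q'\in\cH_0\otimes\cH_1+\cH_1\otimes\cH_0$ is $O(r/R^2)$. Since $E$ has rank two and $T$ is antisymmetric, $\det(1-\alpha TE)=(1-\frac12\alpha\tr TE)^2$. Expand $\log\det(1-TQ)$ in traces and use \eqref{eq:trace}. With $T_F(\cdot)=-\frac12\sum_\xi\pi_\xi F(\xi)\tr(T^\xi\,\cdot\,)$, we obtain
\begin{equation}\label{eq:exp}
P_SF(\xi')=\av F+\alpha T_F(E)+T_F(Q')+O\bigl((r/R)^3\av{|F|}\bigr).
\end{equation}
The second and third terms are at most $C(r/R)\av{|F|}$ and $C(r/R)^2\av{|F|}$. The eigenvalues of the quarter turn on $\cH_0\otimes\cH_1$ are $-1$ and $\pm i$. Hence the third term vanishes if $F$ is invariant.

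It remains to identify $T_F(E)$. Let $z,w$ be the corners of a distant edge $e$. Then $\av{F\en_e}=T_F(Q_e)$, where $Q_e=\pm\bigl(G(\cdot,z)\otimes G(\cdot,w)-G(\cdot,w)\otimes G(\cdot,z)\bigr)$. By (F2) and (F4), $\av{F\en_e}=\alpha'_eT_F(E)+O_F(|e|^{-3})$, with $\alpha'_e$ independent of $F$ and $r$. Taking $F=\en_{e_0}$ and comparing with \eqref{eq:ee}, we see that $|e|^2\alpha'_e$ has a finite non-zero limit. So $a(F)$ exists and is a fixed non-zero multiple of $T_F(E)$. All claims now follow from \eqref{eq:trace} and \eqref{eq:exp}.
\end{proof}

The next lemma is a lattice form of the absence of $\en$ in the fusion rule for $\en\times\en$ \cite[Section 6]{CHI}.

\begin{lem}\label{lem:noeps}
Let $F,F'$ be centered even local functions, and let $F'_x$ be the translate of $F'$ by $x$. Then $a(FF'_x)=O(|x|^{-2})$ as $x\to\infty$.
\end{lem}

\begin{proof}
If one factor has charge zero, average the two factors over disjoint boxes of radius $|x|/4$. This does not change the charge of the product, and Proposition \ref{prop:fusion} bounds it by $O(|x|\cdot|x|^{-1}\cdot|x|^{-2})$.

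By linearity, it remains to treat $a(\en_e\en_{e'})$. By (F1), (F2) and (F4), it is a linear combination of four values of $G$ between the corners of $e$ and those of $e'$, with coefficients depending only on the directions of the edges. Hence it equals $\operatorname{Re}(\alpha/(e-e'))+O(|e-e'|^{-2})$, with $\alpha$ depending only on these directions. Invariance under the half turn forces $\alpha=0$.
\end{proof}

\section{The renormalization map}\label{sec:map}

\subsection{Interactions and markings}

Let $L$ be a large odd integer, and put
\[
s=\lceil\log^2L\rceil,\qquad\delta=L^{-10}.
\]
The \emph{$k$-blocks} are the squares of $L^k\times L^k$ sites centered at the points of $L^k\Z^2$. A \emph{polymer} at scale $k$ is a finite connected set of $k$-blocks, with diagonal adjacency allowed. We also regard it as a set of sites. Its size $|Y|$ is the number of its blocks, and distances at scale $k$ are counted in $k$-blocks.

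A \emph{label} $j=(Y_j,x_j)$ is a polymer with a distinguished block $x_j\in Y_j$, called the anchor. Put $n_j=|Y_j|$. At most $e^{4n}$ labels with $n_j=n$ contain a given block. A label is \emph{short} if $n_j\le s$ and \emph{long} otherwise.

For a $k$-block $x$, let $x^+$ be the $3\times3$ square of $(k+1)$-blocks centered at the one that contains $x$. Put $Y_j^+=x_j^+$ if $j$ is short, and $Y_j^+=\bigcup_{x\in Y_j}x^+$ if $j$ is long. Cutting a walk of length at most $2n_j$ that covers $Y_j$ into pieces of length $L$, we get
\begin{equation}\label{eq:shrink}
|Y_j^+|\le16+32n_j/L .
\end{equation}
For a set $S$ of sites, $\inte S$ consists of the sites of $S$ whose four neighbors lie in $S$.

\begin{defn}
An \emph{interaction} at scale $k$ is a family $V=(V_j)$, where $V_j$ is a centered even function of the spins in $Y_j$. A \emph{marking} for $V$ is a set $\cB$ of short labels such that
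\[
\nm{V_j}\le\delta e^{-6n_j}\qquad\text{for all }j\notin\cB .
\]
Labels in $\cB$ are called \emph{bad}, and the others \emph{good}.
\end{defn}

No bound is imposed on the bad terms. At scale $0$, a family of centered even functions attached to edges is viewed as an interaction by splitting each function equally between the two anchors of its edge. We write $\hat w_0$ for the interaction $(\en_e)$.

\subsection{Definition of the map}

Two bad labels are adjacent if their sets $Y_j^+$ share a block. The connected components are called \emph{clusters}. A cluster $D$ is \emph{mild} if $\bigcup_{j\in D}Y_j$ has diameter at most $4s$. In that case, put $D^+=\bigcup_{j\in D}Y_j^+$ and $H_D=\sum_{j\in D}V_j$. The sets $D^+$ are disjoint, and each fits in a $4\times4$ square of $(k+1)$-blocks.

A site is \emph{frozen} if it lies in $D^+\setminus\inte D^+$ for a mild cluster $D$, or in $Y_j$ for a bad label $j$ whose cluster is not mild. For a polymer $Z$ at scale $k+1$, let $Z^\circ$ be the set of non-frozen sites of $\inte Z$. Let $P^*$ denote conditional expectations in the critical measure tilted by $\exp\sum_{j\in\cB}V_j$.

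For a good label $j$, let $\hat Y_j$ be the union of $Y_j^+$ and all the sets $D^+$ that meet it. Then $|\hat Y_j|\le16|Y_j^+|$, and each $D^+$ is contained in $\hat Y_j$ or disjoint from it. Define
\[
w(Z)=P^*_{Z^\circ}\sum_{\mathcal F}\prod_{j\in\mathcal F}(e^{V_j}-1).
\]
The sum is over the families $\mathcal F$ of good labels such that the sets $\hat Y_j$ are connected through overlaps and have union $Z$.

We use the Koteck\'y--Preiss theorem \cite{KP} in the following form. Suppose that
\begin{equation}\label{eq:KP}
\sum_{Z\ni y}\nm{w(Z)}\,e^{21|Z|}\le1\qquad\text{for every $(k+1)$-block }y.
\end{equation}
Then, in any finite volume, the sum of $\prod w(Z)$ over families of disjoint polymers equals $\exp\sum_ZU^{\rm cl}(Z)$. Here $U^{\rm cl}(Z)$ is an analytic function of the activities $w(Z')$ with $Z'\subset Z$. It vanishes at $w=0$, has linear part $w(Z)$, and satisfies $\nm{U^{\rm cl}(Z)}\le e^{-20|Z|}$. Condition \eqref{eq:KP} is verified below.

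\begin{defn}
Put
\[
U(Z)=U^{\rm cl}(Z)+\sum_{D\text{ mild},\ D^+=Z}\log P_{\inte D^+}e^{H_D}+\sum_{\substack{j\in\cB\text{ in no mild cluster}\\ Y_j^+=Z}}V_j .
\]
The interaction $\cR(V)$ at scale $k+1$ is given by $\cR(V)_{(Z,y)}=\bigl(U(Z)-\av{U(Z)}\bigr)/|Z|$.
\end{defn}

Derivatives of $U$ and $\cR$ are always taken with the marking fixed. We write $\partial_j$ for the derivative in the variable $V_j$. A label is \emph{near} $Z$ if its polymer is within $8$ blocks of scale $k+1$ from $Z$.

\subsection{Properties of the map}

\begin{prop}\label{prop:map}
The following holds for $L$ large.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $U(Z)$ is an even function of the spins in $Z$ and vanishes at $V=0$. It is determined by the terms $V_j$ with $Y_j\subset Z$ and by the set of bad labels near $Z$.
\item For $1\le r\le4$, in the operator norm,
\begin{equation}\label{eq:der}
\nm{\partial_{j_1}\cdots\partial_{j_r}U(Z)}\le Ce^{-20|Z|}e^{n_{j_1}+\dots+n_{j_r}}.
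\end{equation}
\item $\nm{\cR(V)_i}\le\delta e^{-6n_i}$ for every long label $i$.
\item Suppose that only finitely many labels are bad or have $V_j\neq0$. If a local function $F$ depends only on spins outside the sets $Y_j^+$ of these labels, then
\[
\av{Fe^{\sum_jV_j}}=\av{Fe^{\sum_ZU(Z)}}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Claim (i) follows from the construction. Indeed, a mild cluster with $D^+$ meeting $Z$ is recognized by inspecting the bad labels near $Z$.

We prove \eqref{eq:KP} even after up to four terms $V_j$ have been changed by complex functions of norm at most $ce^{-n_j}$. Bad terms outside mild clusters have frozen supports and do not affect $P^*_{Z^\circ}$. For small $c$, the changes inside mild clusters leave the norm of $P^*_{Z^\circ}$ below $2$, whatever the size of the real functions $H_D$. Put $p_j=2\nm{e^{V_j}-1}e^{21|\hat Y_j|}$. By \eqref{eq:shrink}, we have $e^{22|\hat Y_j|}\le Ce^{n_j/2}$. Hence, for every block $y$,
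\[
\sum_{j\text{ good}:\ y\in\hat Y_j}p_je^{|\hat Y_j|}\le C(L^2\delta+c)\le1 .
\]
By induction on the size of a family, the sum of $\prod_ip_i$ over connected families containing $j$ is at most $p_je^{|\hat Y_j|}$. This gives \eqref{eq:KP}. Cauchy's estimates now yield \eqref{eq:der} for $U^{\rm cl}$.

The other two parts of $U(Z)$ occur only for $|Z|\le16$. The last one is linear. The derivatives of $\log P_{\inte D^+}e^{H_D}$ are cumulants in a probability measure, so they are bounded by absolute constants. This proves (ii). For $|Z|>s$ we have $\nm{U(Z)}\le e^{-20|Z|}\le\frac12\delta e^{-6|Z|}$, which proves (iii).

For (iv), expand $\prod_{j\text{ good}}(1+(e^{V_j}-1))$ and split each family into connected components. The corresponding polymers $Z$ are disjoint. By the Markov property of the tilted measure, we may apply $P^*_{Z^\circ}$ to each factor separately. This replaces the product over good labels by $\exp\sum_ZU^{\rm cl}(Z)$. After that, $e^{H_D}$ is the only factor that depends on the spins in $\inte D^+$, and it may be replaced by $P_{\inte D^+}e^{H_D}$.
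\end{proof}

With the empty marking, the linear part of $\cR$ at zero is the map $\cA$ given by
\[
(\cA V)_{(Z,y)}=\frac1{|Z|}\sum_{j:\,Y_j^+=Z}P_{\inte Z}V_j .
\]
Each summand is centered. By \eqref{eq:fusion},
\begin{equation}\label{eq:single}
\nm{P_{\inte Y_j^+}V_j}\le Cn_jL^{-1}\nm{V_j}.
\end{equation}

\section{Random interactions}\label{sec:random}

\subsection{Moments and cumulants}

\begin{defn}
A random interaction at scale $k$ is \emph{admissible} if it is a function of $\omega$ that commutes with the translations by $L^k\Z^2$ and with the quarter turn, and if $V_j$ depends only on the variables $\omega_e$ within distance $10$ of $Y_j$. Admissible markings are defined in the same way. We put
\[
\nm V_q=\sup_je^{10n_j}\bigl(\E\nm{V_j}^q\bigr)^{1/q}.
\]
\end{defn}

All random interactions and markings below are admissible. By Proposition \ref{prop:map}(i), $\cR$ and its derivatives preserve admissibility.

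Two labels are \emph{linked} if their polymers are within distance $30$. The joint cumulant $\cum(V^1,\dots,V^r)$ is a family of tensors $\kappa(j_1,\dots,j_r)$. It is invariant under the lattice symmetries above, and it vanishes unless the labels are connected through links. We call any family with these properties an \emph{$r$-tensor}, and put
\[
\nm\kappa=\sup e^{10(n_{j_1}+\dots+n_{j_r})}\nm{\kappa(j_1,\dots,j_r)},
\]
with the projective tensor norm on the right. We only need $r\le4$. By H\"older's inequality, $\nm{\cum(V^1,\dots,V^r)}\le C\prod_i\nm{V^i}_r$. The map $\cA$ acts on an $r$-tensor in all $r$ factors.

The \emph{mass} of a $1$-tensor and the \emph{variance} of a $2$-tensor are
\[
m(\kappa)=\frac1{2L^k}\sum_{j:\,x_j=0}a(\kappa(j)),\qquad g(\kappa)=\frac1{2L^{2k}}\sum_{j,j':\,x_j=0}(a\otimes a)(\kappa(j,j')).
\]
By Proposition \ref{prop:fusion}, both functionals are bounded uniformly in $k$. For the interaction $(h_e\en_e)$ with i.i.d.\ coefficients, its mean has mass $\E h_e$ and its covariance has variance $\operatorname{Var}h_e$. Since conditional expectations preserve charges,
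\begin{equation}\label{eq:eigen}
m(\cA\kappa)=L\,m(\kappa),\qquad g(\cA\kappa)=g(\kappa).
\end{equation}

\subsection{The linear map}

We write $C_L$ and $O_L$ for constants and bounds that may depend on $L$ but not on $k$.

\begin{lem}\label{lem:lin}
For $L$ large, the norm of $\cA$ on $r$-tensors is at most $CL^{2-r}$, and
\begin{equation}\label{eq:contr}
\nm{\cA\kappa}\le\tfrac14\nm\kappa+C_L|m(\kappa)|\quad(r=1),\qquad\nm{\cA\kappa}\le\tfrac14\nm\kappa+C|g(\kappa)|\quad(r=2).
\end{equation}
For $4\le q\le32$, we have $\nm{\cA W}_q\le CL\nm W_q$ and
\begin{equation}\label{eq:ros}
\nm{\cA W}_q\le\tfrac18\nm W_q+C_L\nm{\E W}+C\nm{\cum(W,W)}^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
At most $|Z|L^2$ translates of a tuple of labels have $Y_{j_1}^+=Z$. Each factor is bounded by \eqref{eq:single}, and the new weight satisfies $e^{11|Y_j^+|}\le Ce^{n_j}$. Summing over linked tuples modulo translations gives the bounds $CL^{2-r}$ and $CL\nm W_q$. The same count shows that long labels contribute at most $CLe^{-s}$ times the norm of the input. So we only consider short labels.

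For a $k$-block $x$, let $\bar\en_x$ be the mean of $\en_e$ over the four edges at its center, and put $\mathsf e_x=L^kP_x\bar\en_x$. This function has charge $L^k$ and is invariant under the quarter turn about $x$. By \eqref{eq:fusion}, $\nm{\mathsf e_x}\le C$ and $\nm{P_{\inte x^+}\mathsf e_x}\le C/L$.

Let $r=1$, and let $F_x$ be the sum of $\kappa(j)$ over short labels with anchor $x$. Then $L^{-k}a(F_x)=2m(\kappa)+O(e^{-s}\nm\kappa)$. The function $F_x-L^{-k}a(F_x)\mathsf e_x$ satisfies \eqref{eq:fusion} with $\Delta=3$, so its image has norm at most $C(s/L)^3\nm\kappa$. Summing over the $L^2$ anchors in a $(k+1)$-block proves the first bound in \eqref{eq:contr}.

Let $r=2$. The pairs whose first anchor $x$ is within distance $3s$ of the boundary of its $(k+1)$-block contribute at most $CsL\cdot L^{-2}\nm\kappa$. For any other pair, both labels have $Y^+=x^+$. In each factor, replace a function $F$ by $L^{-k}a(F)\mathsf e_x$. By \eqref{eq:fusion} with $\Delta=1,2$, the error in the image is at most $C(s/L)^3\nm\kappa$ for each $x$. What remains is $(2g(\kappa)+O(e^{-s}\nm\kappa))(P_{\inte x^+}\mathsf e_x)^{\otimes2}$. Summing over $x$ proves the second bound.

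For \eqref{eq:ros}, it suffices to treat $\E W=0$, with $\frac1{16}$ in place of $\frac18$. Fix a $(k+1)$-block, and let $S$ be the concentric box of radius $0.7L^{k+1}$. By \eqref{eq:smooth}, the short labels anchored in this block contribute a function whose supremum norm is at most $C\av{(\sum_jP_SW_j)^2}^{1/2}$. This is a Hilbert norm. For independent centered variables in a Hilbert space, Rosenthal's inequality \cite{Pi} states that
\[
\Bigl(\E\Bigl|\sum_i\xi_i\Bigr|^q\Bigr)^{1/q}\le C\Bigl(\sum_i\E|\xi_i|^2\Bigr)^{1/2}+C\Bigl(\sum_i\E|\xi_i|^q\Bigr)^{1/q}.
\]
The $L^2$ translates of a label $j$ split into at most $Cn_j^2$ classes of independent terms. By \eqref{eq:fusion}, $\nm{P_SW_j}\le Cn_jL^{-1}\av{W_j^2}^{1/2}$. Also, $\E\av{W_j^2}\le e^{-20n_j}\nm{\cum(W,W)}$. Summing over classes and shapes gives the bound $C\nm{\cum(W,W)}^{1/2}+CL^{2/q-1}\nm W_q$.
\end{proof}

\subsection{Rare regions}

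The next lemma controls the bad terms without any loss of integrability.

\begin{lem}\label{lem:rare}
For $L$ large there is $\pi_L>0$ with the following property. If $\cB$ is a marking for $V$ with $\P(j\in\cB)\le\pi_L$ for all $j$, then for every $W$ and $4\le q\le32$,
\[
\nm{D\cR(V)W-\cA W}_q\le\tfrac18\nm W_q,\qquad\nm{\cR(V)-\cA V}_q\le\tfrac18\nm V_q .
\]
\end{lem}

\begin{proof}
The second bound follows by applying the first one at $uV$, with $W=V$, and integrating over $u\in[0,1]$. For the first, fix $Z$. Let $\Delta_j$ be the contribution of $W_j$, where $Y_j\subset Z$, to the difference at a label with polymer $Z$. By \eqref{eq:der},
\begin{equation}\label{eq:crude}
\nm{\Delta_j}\le Ce^{-20|Z|}e^{n_j}\nm{W_j}.
\end{equation}
So the long labels contribute at most $CL^2e^{-s}\nm W_q$. For a short label $j$, one of three events occurs.

(a) \emph{No label near $Z$ is bad.} Then all terms in $Z$ are good. By \eqref{eq:der} with $r=2$, the bound \eqref{eq:crude} improves by a factor $C|Z|L^2\delta$. The total contribution is at most $CL^4\delta\nm W_q$.

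(b) \emph{Some bad label near $Z$ is not linked to $j$.} This event is independent of $W_j$ and has probability at most $C_L|Z|\pi_L$. By \eqref{eq:crude}, the total contribution is at most $C_L\pi_L^{1/q}\nm W_q$.

(c) \emph{There are bad labels near $Z$, and all of them are linked to $j$.} Then they form a single mild cluster $D$. Set the good terms of $V$ to zero, at the same cost as in (a). Then $\partial_jU(Z)W_j$ either vanishes, or $|Z|\le25$ and it equals
\[
\frac{P_{\inte D^+}(W_je^{H_D})}{P_{\inte D^+}(e^{H_D})}.
\]
Apply \eqref{eq:fusion} to the numerator and the denominator. The ratio is within $CsL^{-1}\nm{W_j}$ of a constant, \emph{whatever the size of $H_D$}, and the constant is removed by centering. The contribution of $W_j$ to $\cA W$ obeys the same bound, by \eqref{eq:single}.

For each $\omega$, at most $Cs^2e^{4n}$ labels with $n_j=n$ are in case (c), because they are all linked to one bad label. For $|Z|\le25$, the maximum of $\nm{W_j}$ over $Y_j\subset Z$ with $n_j=n$ has $L^q$ norm at most $(CL^2e^{4n})^{1/q}e^{-10n}\nm W_q$. Hence this part contributes at most $Cs^3L^{-1/2}\nm W_q$.

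It remains to choose $L$ large and then $\pi_L$ small.
\end{proof}

\subsection{Taylor expansions and the free energy}

The constant extracted in one step, per lattice site, is
\[
u(V)=L^{-2k-2}\sum_{Z\ni0}|Z|^{-1}\E\av{U(Z)}.
\]
Let $\cR_2,\cR_3$ be the symmetric multilinear Taylor coefficients of $\cR$ at zero for the empty marking. For this marking the linear part of $u$ vanishes. We denote its quadratic part by $L^{-2k}q_k(W)$. The form $q_k$ is bounded uniformly in $k$, and
\begin{equation}\label{eq:q}
q_k(W)=q_k(\E W)+O_L(\nm{\cum(W,W)}).
\end{equation}

\begin{lem}\label{lem:taylor}
Let $\gamma\le1$. Suppose that $\nm V_{32}+\nm W_{32}\le\gamma$, $\nm X_{16}\le\gamma^2$, and $\P(j\in\cB)\le\gamma^{32}$ for all $j$. Then, in the norm $\nm\cdot_4$,
\begin{align*}
\cR(V)&=\cA V+\cR_2(V,V)+\cR_3(V,V,V)+O_L(\gamma^4),\\
D\cR(V)W&=\cA W+2\cR_2(V,W)+3\cR_3(V,V,W)+O_L(\gamma^4).
\end{align*}
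Moreover, $Du(V)X+D^2u(V)(W,W)=L^{-2k}\bigl(2q_k(W)+O_L(\gamma^3)\bigr)$.
\end{lem}

\begin{proof}
On the event that no label near $Z$ is bad, use Taylor's formula, \eqref{eq:der} and H\"older's inequality. The complementary event has probability at most $C_L|Z|\gamma^{32}$. By \eqref{eq:der}, the part of every expression in the statement that is attached to $Z$ has $L^8$ norm at most $C_Le^{-19|Z|}$. By H\"older's inequality, its restriction to that event has $L^4$ norm at most $C_Le^{-18|Z|}\gamma^4$.
\end{proof}

Put $H^r=\sum_{Y_j\subset\Lambda_r}V_j$, and define $p(V)=\lim_{r\to\infty}|\Lambda_r|^{-1}\E\log\av{e^{H^r}}$ when the limit exists.

\begin{lem}\label{lem:pressure}
If $\nm V_1<\infty$ and $p(V)$ exists, then $p(V)=u(V)+p(\cR(V))$. Suppose that $V$ depends smoothly on a parameter $\tau$ in an interval. Then $p(V(\tau))$ has Lipschitz constant at most $CL^{-2k}\sup\nm{\partial_\tau V}_1$, and its distributional second derivative is at least $-CL^{-2k}\sup\nm{\partial^2_\tau V}_1$.
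\end{lem}

\begin{proof}
Apply Proposition \ref{prop:map}(iv) with $F=1$ to the interaction and the marking restricted to $\Lambda_r$. The resulting term at $Z$ vanishes unless $Z$ meets $\Lambda_r$, and it equals $U(Z)$ if the $10$-neighborhood of $Z$ lies in $\Lambda_r$. By \eqref{eq:der}, its expected norm is always at most $C_Le^{-19|Z|}\nm V_1$. So the boundary terms sum to $O(r)$, which proves the first claim. The other two follow from $|\partial_\tau\log\av{e^{H^r}}|\le\nm{\partial_\tau H^r}$ and $\partial_\tau^2\log\av{e^{H^r}}\ge-\nm{\partial_\tau^2H^r}$.
\end{proof}

\section{The marginal flow}\label{sec:flow}

From now on, $L$ is fixed so large that the results above hold and the bound $CL^{-1}$ in Lemma \ref{lem:lin} is at most $\frac14$. Constants may depend on $L$. We put $b=\frac8\pi\log L$ and $\hat w_k=L^{-k}\cA^k\hat w_0$. By \eqref{eq:eigen} and \eqref{eq:contr}, the interactions $\hat w_k$ have mass one and are uniformly bounded.

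\subsection{Recursions for the variance and the response}

A \emph{trajectory} of length $N\le\infty$ is a sequence of random interactions $V_k,W_k$ with markings $\cB_k$, such that
\[
V_{k+1}=\cR(V_k),\qquad W_{k+1}=L^{-1}D\cR(V_k)W_k .
\]
We put $m_k=m(\E V_k)$, $g_k=g(\cum(V_k,V_k))$ and $z_k=m(\E W_k)$.

\begin{defn}
Let $\gamma_k>0$ satisfy $0.99\gamma_k\le\gamma_{k+1}\le\gamma_k$. A trajectory is \emph{$K$-regular} if
\begin{gather*}
\nm{V_k}_{32}+\nm{W_k}_{32}\le K\gamma_k\le1,\qquad\P(j\in\cB_k)\le(K\gamma_k)^{32},\\
\nm{W_0-\E W_0}_4\le K\gamma_0^2,\qquad\nm{\E V_0}\le K(|m_0|+\gamma_0^2),
\end{gather*}
and, when $N$ is finite, $|m_N|\le K\gamma_N^2$.
\end{defn}

\begin{prop}\label{prop:flow}
There are bounded sequences $b_k,\tilde b_k$, depending only on $L$, with the following property. Put $\theta_k=\gamma_k+2^{-k}+2^{k-N}$. Every $K$-regular trajectory satisfies
\begin{gather}
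\E V_k=O(\gamma_k^2),\qquad\E W_k=z_k\hat w_k+O(\gamma_k\theta_k),\label{eq:means}\\
\nm{\cum(W_k,V_k)}+\nm{\cum(W_k,W_k)}=O(\gamma_k^3),\label{eq:covs}\\
g_{k+1}=g_k-\tilde b_kg_k^2+O(\gamma_k^4\theta_k),\qquad z_{k+1}=z_k-b_kg_kz_k+O(\gamma_k^3\theta_k).\label{eq:flow}
\end{gather}
The implied constants depend only on $K$ and $L$.
\end{prop}

\begin{proof}
We drop the index $k$ and use a prime for $k+1$. Let $\kappa_r$ be the $r$-th cumulant of $V$, and put
\[
\nu_1=\E W,\quad\nu_2=\cum(W,V),\quad\nu_3=\cum(W,V,V),\quad\tilde\nu=\cum(W,W).
\]
We use two elementary facts, in which $y_k$ is $\gamma_k^r$ or $\gamma_k^r\theta_k$ with $r\le4$, and $x_k\geq0$.
\begin{itemize}
\item \emph{Forward rule.} If $x_{k+1}\le\frac14x_k+O(y_k)$ and $x_0=O(y_0)$, then $x_k=O(y_k)$.
\item \emph{Backward rule.} If $x_k\le\frac14x_{k+1}+O(y_k)$ and $x_N=O(y_N)$, then $x_k=O(y_k)$. For $N=\infty$, the last condition is replaced by boundedness of $x_k$.
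\end{itemize}
Both hold because $0.4y_k\le y_{k+1}\le2y_k$.

By Lemma \ref{lem:taylor}, $\kappa_1'=\cA\kappa_1+O(\gamma^2)$. The backward rule and \eqref{eq:eigen} give $m_k=O(\gamma_k^2)$. The forward rule and \eqref{eq:contr} then give $\kappa_1=O(\gamma^2)$. Likewise, $L^2\tilde\nu'=\cA\tilde\nu+O(\gamma^3)$ gives $\tilde\nu=O(\gamma^3)$. This last bound does not use the condition on $m_N$.

Now insert the expansions of Lemma \ref{lem:taylor} into the cumulants at scale $k+1$. A joint cumulant of products is a sum of products of cumulants, taken over the partitions that connect all the factors \cite{LS}. Each partition defines a multilinear map on tensors. By \eqref{eq:der}, these maps are bounded uniformly in $k$, and they do not depend on the trajectory. We denote such maps by brackets, different occurrences standing for different maps. Using $\kappa_1=O(\gamma^2)$, we obtain
\begin{align*}
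\kappa_4'&=\cA\kappa_4+O(\gamma^5),\\
\kappa_3'&=\cA\kappa_3+[\kappa_2,\kappa_2]+O(\nm{\kappa_4}+\gamma^5),\\
\kappa_2'&=\cA\kappa_2+[\kappa_3]+[\kappa_1,\kappa_2]+[\kappa_2,\kappa_2]+O(\nm{\kappa_4}+\gamma^5),\\
\kappa_1'&=\cA\kappa_1+[\kappa_2]+O(\gamma^3),\\
L\nu_3'&=\cA\nu_3+O(\gamma^4),\\
L\nu_2'&=\cA\nu_2+[\nu_1,\kappa_2]+O(\nm{\nu_3}+\gamma^4),\\
L\nu_1'&=\cA\nu_1+[\nu_2]+[\nu_1,\kappa_1]+[\nu_1,\kappa_2]+O(\nm{\nu_3}+\gamma^4).
\end{align*}
In particular, $g'-g=O(\gamma^3)$ and $z'-z=O(\gamma^2)$. By Lemma \ref{lem:lin} and the forward rule, $\kappa_4=O(\gamma^4\theta)$ and $\nu_3=O(\gamma^3\theta)$.

We next define universal profiles. Let $\hat\kappa_2$ be the covariance of $\cA^k(\omega_e\en_e)$; it has variance one. With the brackets from the corresponding equations, define
\[
\hat\kappa_3'=\cA\hat\kappa_3+[\hat\kappa_2,\hat\kappa_2],\qquad L\hat\nu_2'=\cA\hat\nu_2+[\hat w,\hat\kappa_2],\qquad\hat\kappa_1'=\cA\hat\kappa_1+[\hat\kappa_2].
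\]
The first two sequences start from zero. The third starts from the unique multiple of $\hat w_0$ for which its mass stays bounded. By Lemma \ref{lem:lin}, all profiles are bounded. We claim that
\begin{gather*}
\kappa_2=g\hat\kappa_2+O(\gamma^2\theta),\qquad\nu_1=z\hat w+O(\gamma\theta),\qquad\kappa_3=g^2\hat\kappa_3+O(\gamma^4\theta),\\
\nu_2=zg\hat\nu_2+O(\gamma^3\theta),\qquad\kappa_1=g\hat\kappa_1+O(\gamma^2\theta).
\end{gather*}
These are proved in the order listed, by subtracting the recursions. The first difference has variance zero and the second has mass zero, so \eqref{eq:contr} and the forward rule apply. For the third and fourth, the linear part has norm at most $\frac14$; the initial bound $\nu_2=O(\gamma_0^3)$ follows from the assumption on $W_0$. For the fifth, apply the backward rule to the mass of the difference, and then the forward rule to its norm.

This proves \eqref{eq:means} and \eqref{eq:covs}. Finally, substitute these estimates into the equations for $\kappa_2'$ and $\nu_1'$, and apply $g$ and $m$ respectively. This gives \eqref{eq:flow}, where $\tilde b_k$ and $b_k$ are determined by the brackets evaluated on the profiles.
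\end{proof}

\subsection{Computation of the coefficients}

The individual coefficients depend on the details of the map, but their partial sums can be computed up to a bounded error.

\begin{prop}\label{prop:coef}
Uniformly in $n$,
\[
\sum_{k<n}b_k=bn+O(1),\qquad\sum_{k<n}\tilde b_k=2bn+O(1),\qquad\sum_{k<n}q_k(\hat w_k)=bn+O(1).
\]
\end{prop}

\begin{proof}
Fix $n\ge1$ and put $R=L^n$. Constants do not depend on $n$ unless indicated. There are two edges per site, so \eqref{eq:ee} gives, for any fixed $C$,
\begin{equation}\label{eq:log}
\sum_{e':\,|e'-e|\le CR}\av{\en_e\en_{e'}}=\tfrac8\pi\log R+O(1)=bn+O(1).
\end{equation}
We write $\avg_e$ for the average over edges modulo $R\Z^2$.

\emph{Step 1: exact identities.} Let $V_0$ consist of the functions $\log(1+x_e\en_e)$, centered. If $\sup|x_e|$ is small enough, depending on $n$, we can make $n$ steps with the empty marking. Let $H_e$, $H_{ee'}$, $H_{ee'e''}$ be the partial derivatives of $H=\sum_jV_{n,j}$ at $x=0$, and let $a_e$, $a_{ee'}$, $a_{ee'e''}$ be their charges.

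On short labels, a term of order at most three in $\cR$ involves at most three overlapping $3\times3$ squares, so it is again carried by a short label. By induction, the derivatives above vanish unless their edges are within distance $CR$ of each other, and they depend only on the spins within distance $CR$ of these edges. Moreover, $H_e$ is a convex combination of functions $P_S\en_e$, where $S$ contains the box of radius $R/2$ around $e$. Hence
\begin{equation}\label{eq:He}
a_e=1,\qquad\nm{H_e}\le\sum_j\nm{\partial_{x_e}V_{n,j}}\le C/R .
\end{equation}

For finitely supported $x$, Proposition \ref{prop:map}(iv) shows that $\av{Fe^H}/\av{e^H}$ has the same value at scales $0$ and $n$ whenever $F$ is far away. Thus the same holds for $a(e^H)/\av{e^H}$. With two active edges $e\neq e'$, this quantity is
\[
\frac{x_e+x_{e'}+x_ex_{e'}\,a(\en_e\en_{e'})}{1+x_ex_{e'}\av{\en_e\en_{e'}}}.
\]
Put $\rho_e=H_{ee}+H_e^2-\av{H_e^2}$, which is the second derivative of $e^H/\av{e^H}$ in $x_e$. Differentiating at zero, we get for all $e,e'$
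\begin{align}
a_{ee'}&=\mathbf 1_{e\ne e'}\,a(\en_e\en_{e'})-a(H_eH_{e'}),\label{eq:two}\\
a_{ee'e'}&=-2\cdot\mathbf 1_{e\ne e'}\av{\en_e\en_{e'}}+2\av{H_eH_{e'}}-2a(H_{e'}H_{ee'})-a(H_e\rho_{e'}).\label{eq:three}
\end{align}
With one active edge, $\av{F(1+x_e\en_e)}$ is affine in $x_e$. Hence $\av{F\rho_e}=0$ whenever $F$ depends only on spins at distance more than $CR$ from $e$. In particular, $a(\rho_e)=0$, and $a(H_e\rho_{e'})=0$ unless $|e-e'|\le CR$.

By \eqref{eq:He}, $a(H_eH_{e'})=O(1/R)$ for $|e-e'|\le CR$. Together with \eqref{eq:two} and Lemma \ref{lem:noeps}, this gives
\begin{equation}\label{eq:second}
a_{ee}=O(1/R),\qquad\sum_{e'}a_{ee'}^2=O(1).
\end{equation}

\emph{Step 2: comparison with the flow.} Take $x_e=\tau+\gamma\omega_e$. In this proof, $\omega_e$ takes the values $0,\pm\sqrt3$ with probabilities $\frac23,\frac16,\frac16$, so its first four moments are Gaussian. Consider $V_k$ and $W_k=\gamma L^{-k}\partial_\tau V_k$ at $\tau=0$. As $\gamma\to0$,
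\[
V_k=\gamma\cA^k(\omega_e\en_e)+O_n(\gamma^2),\quad W_k=\gamma\hat w_k+O_n(\gamma^2),\quad m_n=\tfrac12\gamma^2R\avg_ea_{ee}+O_n(\gamma^3).
\]
By Lemma \ref{lem:lin} and \eqref{eq:second}, for $\gamma$ small depending on $n$, this is a $K$-regular trajectory of length $n$, with $\gamma_k\equiv\gamma$ and $K$ independent of $n$.

Put $S_n=-\frac12\avg_e\sum_{e'}a_{ee'e'}$. The number $g_n$ is the variance per edge of the total charge. Expanding this charge in the first two Hermite levels gives
\begin{align*}
z_n&=\gamma(1-\gamma^2S_n)+O_n(\gamma^4),\\
g_n&=\gamma^2(1-2\gamma^2S_n)+\tfrac12\gamma^4\avg_e\sum_{e'}a_{ee'}^2+O_n(\gamma^5).
\end{align*}
Also, $z_0=\gamma+O(\gamma^3)$ and $g_0=\gamma^2+O(\gamma^4)$. Compare with the sum of \eqref{eq:flow} over $k<n$, and let $\gamma\to0$. By \eqref{eq:second}, we obtain $\sum_{k<n}b_k=S_n+O(1)$ and $\sum_{k<n}\tilde b_k=2S_n+O(1)$.

\emph{Step 3: $S_n=bn+O(1)$.} Sum \eqref{eq:three} over $|e'-e|\le CR$ and average over $e$. The first term gives $-2bn+O(1)$, by \eqref{eq:log}. The second gives $O(1)$, by \eqref{eq:He}.

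For the third term, note that
\[
\cum(W_n,V_n)=\gamma^3R^{-1}\sum_{e,e'}\partial_{x_e}\partial_{x_{e'}}V_n\otimes\partial_{x_{e'}}V_n+O_n(\gamma^4).
\]
By \eqref{eq:covs}, the sum is a $2$-tensor of norm $O(R)$. Multiply its two factors, take the charge, and sum over pairs of labels modulo translations. This is a functional of norm $O(R)$, and its value is $2R^2\avg_e\sum_{e'}a(H_{e'}H_{ee'})$. So the third term gives $O(1)$.

For the last term, write $\rho_{e'}=\sum_y\rho_{e',y}$, where $y$ runs over the $n$-blocks and
\[
\rho_{e',y}=\sum_{j\text{ with anchor }y}\bigl(\partial_{x_{e'}}^2V_{n,j}+H_{e'}\partial_{x_{e'}}V_{n,j}-\av{H_{e'}\partial_{x_{e'}}V_{n,j}}\bigr).
\]
Put $\varphi_y=\sum_{e'}\rho_{e',y}$. We have $\sum_{e'}\partial^2_{x_{e'}}V_n=\lim_{\gamma\to0}2\gamma^{-2}\E V_n$, so \eqref{eq:means} and \eqref{eq:He} give $\nm{\varphi_y}\le C$. The function $\varphi_y$ is centered, is supported within distance $CR$ of $y$, and is invariant under the quarter turn about $y$. By periodicity, its charge is $2R^2\avg_{e'}a(\rho_{e'})=0$.

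Let $d$ be the distance from $e$ to $y$ in lattice units. For $d\le CR$, we have $a(H_e\varphi_y)=O(1)$. For larger $d$, average the two factors over disjoint boxes of radius $d/4$. Proposition \ref{prop:fusion}, with $\Delta=3$ for $\varphi_y$, gives $|a(H_e\varphi_y)|\le Cd\cdot d^{-1}(R/d)^3$. Thus $\sum_y|a(H_e\varphi_y)|\le C$.

Finally, $\sum_{e'}a(H_e\rho_{e'})=\sum_ya(H_e\varphi_y)$. Indeed, the partial sums over $\Lambda_M$ differ by $O_n(M)$ terms $a(H_e\rho_{e',y})$ with $y$ near the boundary of $\Lambda_M$, and each is $O_n(M^{-2})$ by Lemma \ref{lem:noeps}. This proves the first two claims.

\emph{Step 4: the constants.} Now start from $V_0=(x_e\en_e)$, which has the same first derivatives $H_e$. Let $c_{ee'}$ be the second derivatives at zero of the sum of all constants extracted in the $n$ steps. They vanish unless $|e-e'|\le CR$. Proposition \ref{prop:map}(iv) with $F=1$ gives $c_{ee'}=\av{\en_e\en_{e'}}-\av{H_eH_{e'}}$. When all $x_e$ are equal, the derivative of $V_k$ at zero is $L^k\hat w_k$. Hence
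\[
\sum_{k<n}q_k(\hat w_k)=\avg_e\sum_{e'}c_{ee'}=bn+O(1),
\]
by \eqref{eq:log} and \eqref{eq:He}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We return to the given law of $\omega_e$, on which constants may now depend. Put
\[
\tau=\frac{\beta-\beta_0}{\sqrt2},\qquad\gamma_0=\frac{\lambda\beta_0}{\sqrt2},\qquad\gamma_k=(\gamma_0^{-2}+2bk)^{-1/2},\qquad\ell_k=\gamma_0L^{-k}.
\]
For $e=(vv')$ we have $(\beta J_e-\beta_0)\sigma_v\sigma_{v'}=h_e(\en_e+1)$, where $h_e=\tau+(\gamma_0+\lambda\tau)\omega_e$. Let $V_0(\tau)=(h_e\en_e)$. The free energy does not depend on boundary conditions, so
\begin{equation}\label{eq:f}
f(\beta)=\mathrm{const}+2\tau+p(V_0(\tau)).
\end{equation}
We will use the elementary bounds
\begin{equation}\label{eq:sums}
\sum_{i<k}\gamma_i\le C\gamma_k^{-1},\qquad\sum_{i\ge k}\gamma_i^3\le C\gamma_k .
\end{equation}

\subsection{The choice of the critical temperature}

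We construct nested closed intervals $I_k$ of half-length $\ell_k$, starting from $I_0=[-\ell_0,\ell_0]$. Given $V_k(\tau)$ on $I_k$, we use one marking for the whole interval:
\[
\cB_k=\Bigl\{j\text{ short}:\ \sup_{\tau\in I_k}\nm{V_{k,j}(\tau)}>\delta e^{-6n_j}\Bigr\}.
\]
By Proposition \ref{prop:map}(iii), this is a marking for every $V_k(\tau)$. We put $V_{k+1}=\cR(V_k)$. The marking does not depend on $\tau$, so $V_{k+1}$ is smooth in $\tau$. By \eqref{eq:der} and the boundedness of $\omega$, its first three derivatives satisfy deterministic bounds for each fixed $k$, which justifies differentiation under $\E$. Put
\[
W_k=\ell_k\partial_\tau V_k,\qquad X_k=\ell_k^2\partial_\tau^2V_k .
\]
For each $\tau$, the pairs $(V_k,W_k)$ form a trajectory, and $z_k=\ell_k\partial_\tau m_k$.

\begin{prop}\label{prop:tune}
There is $K$ such that, for $\lambda$ small, the intervals can be chosen with the following properties for all $k$.
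\begin{enumerate}[label=\textup{(\roman*)}]
\item On $I_k$, we have $\nm{V_k}_{32}+\nm{W_k}_{32}\le K\gamma_k$.
\item The function $m_k$ vanishes at a point $\tau_k$ within $\ell_k/10$ of the center of $I_k$. This point is the center of $I_{k+1}$.
\end{enumerate}
Moreover, $\nm{X_k}_{16}=O(\gamma_k^2)$ on $I_k$. At the point $\tau_c\in\bigcap_kI_k$, the infinite trajectory is regular, $\tau_c=O(\gamma_0^2)$, and
\begin{equation}\label{eq:z}
z_k(\tau_c)=\gamma_k\bigl(\zeta+O(\gamma_k)\bigr)\qquad\text{with }\zeta=1+O(\gamma_0).
\end{equation}
\end{prop}

\begin{proof}
For $k=0$ and $K$ large, (i) and (ii) hold with $\tau_0=0$. Suppose that they hold for $k\le N$. In this proof $C$ does not depend on $K$, while $O_K$ may. The amplitude $\lambda$ is small depending on $K$, but not on $N$.

\emph{Moment inequalities.} Bound the supremum over $I_k$ by the value at the center plus the integral of the derivative. Markov's inequality then gives $\P(j\in\cB_k)\le(3K\gamma_k/\delta)^{32}$. So Lemmas \ref{lem:lin} and \ref{lem:rare} and \eqref{eq:der} give, for $k\le N$ and $\tau\in I_k$,
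\begin{align}
\nm{V_{k+1}}_{32}&\le\tfrac14\nm{V_k}_{32}+C\nm{\E V_k}+C\nm{\cum(V_k,V_k)}^{1/2},\label{eq:bV}\\
\nm{W_{k+1}}_{32}&\le\tfrac14\nm{W_k}_{32}+C\nm{\E W_k}+C\nm{\cum(W_k,W_k)}^{1/2},\label{eq:bW}\\
\nm{X_{k+1}}_{16}&\le\tfrac14\nm{X_k}_{16}+C\nm{W_k}_{32}^2 .\notag
\end{align}
The last line uses $L^2X_{k+1}=D\cR(V_k)X_k+D^2\cR(V_k)(W_k,W_k)$. Since $X_0=0$, we get $\nm{X_k}_{16}=O_K(\gamma_k^2)$ on $I_k$ for $k\le N+1$.

\emph{The flow at $\tau_N$.} The trajectory of length $N$ at $\tau_N$ is regular, with a constant depending only on $K$. By \eqref{eq:means}, $\tau_N=m_0=O_K(\gamma_0^2)$. Thus $g_0^{-1}=\gamma_0^{-2}+O_K(1)$, and $z_0=\gamma_0$. As long as $g_k\ge\gamma_k^2/2$, \eqref{eq:flow} gives $g_{k+1}^{-1}-g_k^{-1}=\tilde b_k+O_K(\theta_k)$. By Proposition \ref{prop:coef}, \eqref{eq:sums} and induction on $k$,
\begin{equation}\label{eq:g}
g_k=\gamma_k^2\bigl(1+O_K(\gamma_k)\bigr),\qquad k\le N .
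\end{equation}
We also have $\log(\gamma_{k+1}/\gamma_k)=-b\gamma_k^2+O(\gamma_k^4)$. Hence, as long as $z_k\ge\gamma_k/2$,
\begin{equation}\label{eq:zz}
\log\frac{z_{k+1}}{\gamma_{k+1}}-\log\frac{z_k}{\gamma_k}=(b-b_k)\gamma_k^2+O_K(\gamma_k^2\theta_k).
\end{equation}
The partial sums of $b-b_k$ are bounded, and $\gamma_k^2$ decreases. Summation by parts and \eqref{eq:sums} give $z_k=\gamma_k(1+O_K(\gamma_0))$ for $k\le N$.

\emph{Closing the induction.} At $\tau_N$, \eqref{eq:contr} and Lemma \ref{lem:taylor} give
\begin{align*}
\nm{\cum(V_{k+1},V_{k+1})}&\le\tfrac14\nm{\cum(V_k,V_k)}+Cg_k+O_K(\gamma_k^3),\\
\nm{\E W_{k+1}}&\le\tfrac14\nm{\E W_k}+Cz_k+O_K(\gamma_k^2).
\end{align*}
Hence $\nm{\cum(V_k,V_k)}\le C\gamma_k^2$ and $\nm{\E W_k}\le C\gamma_k$ for $k\le N$. By the bound on $X_k$, the second estimate holds throughout $I_N$. We also have $\E V_k=O_K(\gamma_k^2)$ at $\tau_N$. As noted in the proof of Proposition \ref{prop:flow}, $\cum(W_k,W_k)=O_K(\gamma_k^3)$ throughout $I_N$.

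Now \eqref{eq:bV} and \eqref{eq:bW} give $\nm{V_{N+1}(\tau_N)}_{32}\le C_1\gamma_{N+1}$, and $\nm{W_{N+1}}_{32}\le C_1\gamma_{N+1}$ on $I_N$, with $C_1$ independent of $K$. Integrating in $\tau$ proves (i) on $I_{N+1}$, provided that $K\ge3C_1$.

Next, $m_{N+1}(\tau_N)=Lm_N(\tau_N)+O_K(\gamma_N^2)=O_K(\gamma_N^2)$. On $I_{N+1}$,
\[
\ell_{N+1}\partial_\tau m_{N+1}=z_{N+1}=z_N(\tau_N)+O_K(\gamma_N^2)\ge\gamma_N/2 .
\]
So $m_{N+1}$ vanishes within distance $O_K(\gamma_N)\ell_{N+1}$ of $\tau_N$. This proves (ii).

By (i), the infinite trajectory at $\tau_c$ is regular, so $\tau_c=m_0=O(\gamma_0^2)$. The proofs of \eqref{eq:g} and \eqref{eq:zz} apply to it. The sum of the right-hand sides of \eqref{eq:zz} over the indices from $k$ to infinity is $O(\gamma_k)$, which gives \eqref{eq:z}.
\end{proof}

\subsection{Summation over scales}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:cross}]
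Put $\beta_c=\beta_0+\sqrt2\,\tau_c$ and $u_k(\tau)=u(V_k(\tau))$. By \eqref{eq:f} and Lemma \ref{lem:pressure}, for $\tau\in I_n$,
\[
f=\mathrm{const}+2\tau+\sum_{k<n}u_k(\tau)+p(V_n(\tau)).
\]

We first consider the extracted terms. On $I_k$ we have $\nm{W_k(\tau)-W_k(\tau_c)}_{16}=O(\gamma_k^2)$. Combining Lemma \ref{lem:taylor} with \eqref{eq:q}, \eqref{eq:means}, \eqref{eq:covs} and \eqref{eq:z}, we get
\[
\gamma_0^2u_k''(\tau)=2\zeta^2q_k(\hat w_k)\gamma_k^2+r_k(\tau),\qquad|r_k(\tau)|\le C\gamma_k^2(\gamma_k+2^{-k})\quad\text{on }I_k .
\]
The functions $r_k$ are continuous, and their bounds sum to $O(\gamma_0)$. By Proposition \ref{prop:coef} and summation by parts, the series $\sum_k(q_k(\hat w_k)-b)\gamma_k^2$ converges, with partial sums $O(\gamma_0^2)$. The difference between $\sum_{k<n}2b\gamma_k^2$ and $\log(1+2b\gamma_0^2n)$ also converges and is $O(\gamma_0^2)$. Therefore
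\begin{equation}\label{eq:total}
\sum_{k<n}u_k''(\tau)=\zeta^2\gamma_0^{-2}\log(1+2b\gamma_0^2n)+c_n(\tau),\qquad|c_n(\tau)|\le C\gamma_0^{-1}\quad\text{on }I_n .
\end{equation}
For fixed $\lambda$, dominated convergence shows that $c_n(\tau)$ tends to a constant as $n\to\infty$, uniformly in $\tau\in I_n$.

We next consider the remainder. By Lemma \ref{lem:pressure}, $p(V_n(\tau))$ has Lipschitz constant at most $C\ell_n\gamma_n\gamma_0^{-2}$ on $I_n$, and its second derivative is at least $-C\gamma_n^2\gamma_0^{-2}$. So this second derivative is a measure whose total variation on the interior of $I_n$ is at most
\begin{equation}\label{eq:rem}
C\ell_n\gamma_n\gamma_0^{-2}.
\end{equation}

Let $0<t\le\lambda/10$, and let $n\ge0$ be the largest integer with $t/\sqrt2\le\ell_n/2$. By Proposition \ref{prop:tune}(ii), the interval $|\beta-\beta_c|\le t$ corresponds to a subset of the interior of $I_n$. We also have $\ell_n\le Ct$ and $bn=\frac8\pi\log(\lambda/t)+O(1)$. Since $\partial_\beta^2=\frac12\partial_\tau^2$, we put
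\[
A=\frac{\zeta^2}{2\gamma_0^2}=\frac{\zeta^2}{\lambda^2\beta_0^2}.
\]

Fix $\lambda$ and let $t\downarrow0$. Then $\gamma_n\to0$. By \eqref{eq:total} and \eqref{eq:rem}, there is a constant $B$ such that $f''(d\beta)-(A\log\log(1/t)+B)\,d\beta$ has total variation $o(t)$ on $[\beta_c-t,\beta_c+t]$. Since $\int_0^t|\log\log(1/t')-\log\log(1/t)|\,dt'=o(t)$, this proves the claim about \eqref{eq:TV}. In particular, $f''$ has no atom at $\beta_c$. Integrating twice gives \eqref{eq:main}, and Theorem \ref{thm:main} is proved.

The same two estimates show that, uniformly in $\lambda$ and $t$, the difference quotients of $f'_\pm$ between $\beta_c$ and either of the points $\beta_c\pm t$ equal $A\log(1+2b\gamma_0^2n)+O(\lambda^{-1})$. Replacing $2b\gamma_0^2n$ by $\frac8\pi\beta_0^2\lambda^2\log(1/t)$ changes this by $O(\log(1/\lambda))$. This proves Theorem \ref{thm:cross}.
\end{proof}

\begin{rem}\label{rem:general}
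Planarity and ferromagnetism were used only for the pure model. Replace $\sum_e\omega_e\sigma_v\sigma_{v'}$ by $\sum_{x\in\Z^2}\Phi_x$, where $\Phi_x$ are the translates of a bounded function $\Phi_0(\omega,\sigma)$ of finitely many variables. Assume that $\Phi_0$ is even in $\sigma$ and invariant under the quarter turn, that $\E\Phi_0=0$, and that
\[
\mathsf v=\tfrac12\sum_x\operatorname{Cov}\bigl(a(\Phi_0),a(\Phi_x)\bigr)>0 .
\]
For $L$ large, the centered functions $\Phi_x$ are carried by short labels at scale $0$. With $\gamma_0=\lambda\beta_0\sqrt{\mathsf v}$, the initial data satisfy $m_0=\tau$, $z_0=\gamma_0$, $g_0=\gamma_0^2(1+O(\tau))$ and $X_0=0$, as before. So Theorem \ref{thm:main} holds for this model with the same proof, and with $A=(1+O(\lambda))/(2\gamma_0^2)$.
\end{rem}

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:fermion}}

The idea is that a fermion smeared along a row is a bounded operator. After a quarter turn if necessary, the vertical distance between $z$ and $w$ is at least $\rho$.

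\emph{Reduction to two rows.} Translate $z$ and $w$ by at most $\rho/10$ in each coordinate, dragging the disorder line along, and let $\Psi(z',w')$ be the resulting correlation. The proof of s-holomorphicity in \cite[Section 2.3]{CHI} is local, so $\Psi$ is discrete harmonic in each variable. By the discrete mean value property,
\[
\Psi(z,w)=\sum_{z',w'}\alpha(z')\alpha'(w')\Psi(z',w'),\qquad|\alpha|,|\alpha'|\le C\rho^{-2}.
\]
There are $O(\rho^2)$ pairs of rows, and the restriction of $\alpha$ or $\alpha'$ to a row has $\ell^2$ norm $O(\rho^{-3/2})$. So it suffices to show that, for real weights each supported on one row,
\begin{equation}\label{eq:rows}
\Bigl|\sum_{z',w'}\alpha(z')\alpha'(w')\Psi(z',w')\Bigr|\le C\nm F\,\nm\alpha_{\ell^2}\nm{\alpha'}_{\ell^2}.
\end{equation}

\emph{Transfer matrix.} By uniqueness of the Gibbs measure, we may work in a wide vertical strip with free boundary conditions. Replace the disorder line by two horizontal rays going to the left boundary. This amounts to flipping the spins in a finite region, which does not change as $z',w'$ move along their rows. It replaces $F$ by a function with the same support and norm.

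Let $\mathsf T$ be the symmetric row-to-row transfer matrix, normalized to have norm one, and let $\Omega$ be its positive unit eigenvector. Let $\mathsf X_i$ flip the spins in the columns up to $i$. A fermion whose dual vertex lies between the columns $i$ and $i+1$ acts as a fixed linear combination of $\sigma_i\mathsf X_i$ and $\sigma_{i+1}\mathsf X_i$. Each of these two families consists of anticommuting orthogonal matrices with a common square $\pm1$. Hence the fermion smeared with $\alpha$ has norm at most $C\nm\alpha_{\ell^2}$.

Let $I$ be the shortest segment of the row containing all the columns involved. The smeared fermion is an operator $\mathsf B$ on the spins in $I$, tensored with the flip of the spins to the left of $I$. Write a configuration of the row as $(\xi,\kappa)$, where $\xi$ is its part on $I$, and let $\kappa\mapsto\tilde\kappa$ be this flip. Define $I'$, $\mathsf B'$ and $(\xi',\kappa')$ for the other row, which we assume to be the upper one.

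\emph{Insertion of $F$.} Let $\phi_1,\phi_2,\phi_3$ be the configurations on the parts of the support of $F$ that lie strictly below, between and above the two rows. Decompose according to their values:
\[
\Omega=\sum_{\phi_1}\Omega^{\phi_1},\qquad\mathsf T^d=\sum_{\phi_2}\mathsf M^{\phi_2},\qquad\Omega=\sum_{\phi_3}\Omega^{\phi_3},
\]
where $d$ is the distance between the rows. Subscripts $\kappa,\kappa'$ will denote the blocks obtained by fixing these variables, and the norms below are Euclidean and operator norms. The left-hand side of \eqref{eq:rows} is at most
\begin{equation}\label{eq:blocks}
\nm F\,\nm{\mathsf B}\,\nm{\mathsf B'}\sum_{\kappa,\kappa'}\ \sum_{\phi_1,\phi_2,\phi_3}\nm{\Omega^{\phi_1}_{\tilde\kappa}}\,\nm{\mathsf M^{\phi_2}_{\kappa\kappa'}}\,\nm{\Omega^{\phi_3}_{\tilde\kappa'}}.
\end{equation}

Apply Lemma \ref{lem:mix} around $I$, with $\kappa$ frozen. It shows that the positive vectors $\Omega_\kappa^{\phi_1}$ are proportional to each other, up to a bounded factor in each entry. Hence $\sum_{\phi_1}\nm{\Omega^{\phi_1}_\kappa}\le C\nm{\Omega_\kappa}$, and the same holds for $\phi_3$.

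Applying the lemma around $I$ and then around $I'$, we also find that, up to a bounded factor in each entry,
\[
\mathsf M^{\phi_2}_{\kappa\kappa'}(\xi,\xi')\asymp v_\kappa(\xi)\,\mathsf m^{\phi_2}(\kappa,\kappa')\,v'_{\kappa'}(\xi').
\]
Here $v_\kappa$ and $v'_{\kappa'}$ are positive unit vectors depending only on $\kappa$ and $\kappa'$ respectively. Put $\mathsf m=\sum_{\phi_2}\mathsf m^{\phi_2}$. Then $\sum_{\phi_2}\nm{\mathsf M^{\phi_2}_{\kappa\kappa'}}\le C\mathsf m(\kappa,\kappa')$. Moreover, $\mathsf T^d\ge c\,v\,\mathsf m\,v'$ entrywise and $\nm{\mathsf T^d}=1$, so the matrix $\mathsf m$ has norm at most $C$. Since $\sum_\kappa\nm{\Omega_\kappa}^2=1$, the sum in \eqref{eq:blocks} is bounded by a constant. This proves \eqref{eq:rows} and the lemma. \qed

\end{document}
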